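\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}

\newcommand{\bC}{{\mathbb C}}
\newcommand{\bK}{{\mathbb K}}
\newcommand{\bL}{{\mathbb L}}
\newcommand{\bP}{{\mathbb P}}
\newcommand{\bQ}{{\mathbb Q}}
\newcommand{\bV}{{\mathbb V}}
\newcommand{\bW}{{\mathbb W}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\cQ}{{\mathcal Q}}
\newcommand{\cR}{{\mathcal R}}
\newcommand{\T}{\Theta}
\newcommand{\tX}{\widetilde{X}}
\newcommand{\ra}{\rightarrow}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Pen}{\operatorname{Pen}}
\newcommand{\Wr}{\operatorname{Wr}}
\newcommand{\Hg}{\operatorname{Hg}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\dv}{\operatorname{div}}

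\theoremstyle{definition}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{remark}[proposition]{Remark}
\newtheorem{notation}[proposition]{Notation}
\numberwithin{equation}{section}

\begin{document}

\title[The general Hodge conjecture for Prym theta divisors]
{The general Hodge conjecture for the theta divisor of a Prym variety}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 14C30; Secondary 14H40, 14H51, 14D07}

\begin{abstract}
We prove the general Hodge conjecture, in every degree and every coniveau, for the intersection cohomology of the theta divisor of a very general Prym variety of arbitrary dimension $g$. Apart from copies of the cohomology of the Prym variety, this cohomology has one summand of each coniveau $1\le c\le (g-1)/2$. It comes from the variety of pencils of degree $g+1-c$ on the base curve. A monodromy theorem for varieties of pencils shows that these summands have no Hodge substructures of smaller level.
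\end{abstract}

\maketitle

\tableofcontents

\section*{Introduction}

Consider a complex principally polarized abelian variety ({\em ppav}) $(A,\T)$ of dimension $g\ge3$. When $\T$ is smooth, the only part of its rational cohomology which is not determined by $A$ is
\[
\bK:=\ker\bigl(H^{g-1}(\T,\bQ)\longrightarrow H^{g+1}(A,\bQ)\bigr).
\]
The level of this Hodge structure, that is, the largest $|p-q|$ with $\bK^{p,q}\neq0$, is $g-3$. According to the general Hodge conjecture, a Hodge substructure of level at most $m-2c$ in the $m$-th cohomology of a smooth projective variety should vanish outside a closed algebraic subset of codimension at least $c$. In particular $\bK$ should be supported on a divisor.

Izadi and van Straten \cite{IvS} proved this for $g=4$, and Izadi, Tam\'as and Wang \cite{ITW} proved it for a general ppav of dimension $5$. They deduced the whole conjecture for the theta divisor of a very general abelian fivefold. The case $g=5$ was made more precise in \cite{IW2} and \cite{CDI}, and \cite{IW1} surveys the problem. These results rest on the fact that a general ppav of dimension at most $5$ is a Prym variety.

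We treat Prym varieties of all dimensions, and all values of $m$ and $c$. Let $\pi:\tX\ra X$ be a connected \'etale double cover of a curve of genus $g+1$, with Prym variety $(A,\T)$. For $g\geq6$ the divisor $\T$ is singular, so we use its intersection cohomology. We also use the variety
\[
S:=\{D\in\tX^{(2g)}\ :\ \pi_*D\in|K_X|,\ h^0(D)\text{ is even}\}.
\]
For a general cover, $S$ is smooth and projective, the Abel map $\phi:S\ra\T$ is generically a $\bP^1$-bundle, and $H^\bullet(S)\cong IH^\bullet(\T)\otimes H^\bullet(\bP^1)$.

\begin{theorem}\label{mainthm}
Let $(A,\T)$ be a very general Prym variety of dimension $g\geq3$. For all $m$ and $c$, every Hodge substructure of $IH^m(\T,\bQ)$ of level at most $m-2c$ vanishes outside a closed algebraic subset of $\T$ of codimension at least $c$. Moreover, the general Hodge conjecture holds, in every degree and every coniveau, for the smooth projective variety $S$.
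\end{theorem}

This also gives the homological form of the conjecture, which is the one customary for singular varieties (compare \cite[\S7]{Ja}).

\begin{corollary}\label{maincor}
For $(A,\T)$ as above, every Hodge substructure of level at most $2k-m$ of the lowest weight part $W_{-m}H_m(\T,\bQ)$ comes from the homology of a closed algebraic subset of dimension at most $k$. In particular, all Hodge classes in $W_{-2k}H_{2k}(\T,\bQ)$ are algebraic.
\end{corollary}

The cover $\pi$ defines a local system $\bL$ of rank one and order two on the variety $G^1_d=G^1_d(X)$ of pencils of degree $d$. For $1\le c\le (g-1)/2$ and $X$ general, $G^1_{g+1-c}$ is smooth of dimension $g-1-2c$. Put
\[
\bK_1:=H^{g-3}(G^1_g,\bL)^+(-1),\qquad
\bK_c:=H^{g-1-2c}(G^1_{g+1-c},\bL)(-c)\quad(c\geq2).
\]
The sign $+$ denotes invariants under an involution which comes from $L\mapsto K_X-L$ (see Section \ref{secoutline}). The proof of Theorem \ref{mainthm} goes through the following description of $IH^\bullet(\T)$.

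\begin{theorem}\label{thmdec}
For a general Prym variety of dimension $g\geq3$ there are isomorphisms of Hodge structures
\begin{align*}
IH^m(\T)&\cong\bigoplus_{i\geq0}H^{m-4i}(A)(-2i)\qquad\text{for }m<g-1,\\
IH^{g-1}(\T)&\cong\bigoplus_{i\geq0}H^{g-1-4i}(A)(-2i)\ \oplus\bigoplus_{1\le c\le(g-1)/2}\bK_c .
\end{align*}
For a very general Prym variety, every nonzero Hodge substructure of $\bK_c$ has level exactly $g-1-2c$.
\end{theorem}

Most of the work goes into the last assertion, which we derive from a monodromy theorem.

\begin{theorem}\label{thmmon}
Suppose $g\geq5$, $d\le g$ and $\rho:=2d-g-3\geq0$. As the cover varies, the groups $H^\rho(G^1_d,\bL)$ form a variation of rational Hodge structure which is irreducible if $d<g$ and is the sum of two irreducible variations if $d=g$. Each irreducible summand has a nonzero component of type $(\rho,0)$.
\end{theorem}

The monodromy is hard to approach through Picard--Lefschetz theory alone, because $G^1_d$ acquires many singular points at once along the Gieseker--Petri divisors. We use characteristic varieties instead. A computation on a hyperelliptic curve shows that every nonzero subvariation is singular along some divisor. By repeatedly letting pencils acquire base points, we show that its characteristic variety then contains the conormal bundle of the trigonal locus. There the vanishing cycles form a representation of a Weyl group of type $D$, of length at most two.

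Several ingredients are borrowed. The variety $S$ is one of the special subvarieties of Welters and Beauville \cite{We81,Be82}. The double cover of $G^1_5$ defined by $\bL$ is the base of the family of curves in \cite{ITW}. The splitting of local systems in Proposition \ref{propS} is the one used by Yun and Zhang \cite[\S8]{YZ} in a different context, and Proposition \ref{propZ} is a case of Jiang's projectivization formula \cite{Ji}. Our dimension counts follow the method of Arbarello and Cornalba \cite{AC}. For the Betti numbers of $G^r_d$ with constant coefficients, see \cite{FF}.

Section \ref{secS} expresses the cohomology of $S$ in terms of symmetric products of $X$ and varieties of pencils.

Section \ref{secfamily} introduces the universal variety of pencils, its critical locus and the direct image of $\bL$.

Section \ref{secoutline} states three propositions and deduces the theorems from them.

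Section \ref{seclocal} describes the critical locus locally. This is used in Section \ref{sectrig} to prove the first two propositions. The third proposition and the dimension counts are proved in the Appendix (Section \ref{secAppx}).

\begin{remark}
For $g=5$, Theorem \ref{thmdec} reads $\bK\cong\bQ(-2)\oplus\bK_1\oplus\bK_2$, with summands of ranks $1$, $72$ and $5$. Theorem \ref{mainthm} then gives a new proof of the main theorem of \cite{ITW}, since a supporting divisor at a very general point spreads out over a Zariski open set. For $g\geq6$ a general ppav is not a Prym variety. We do not prove the conjecture for its theta divisor, and as far as we know that case remains open.
\end{remark}

\section*{Notation and Conventions}

\begin{enumerate}
\item Cohomology has rational coefficients. Pure Hodge structures and their variations are polarizable, hence semisimple. A very general Prym variety is the Prym variety of a cover lying outside a countable union of proper closed subvarieties of the irreducible moduli space $\cR_{g+1}$.

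\item The curve $X$ has genus $h:=g+1$ and canonical class $K$. Write $\pi_*\bQ=\bQ\oplus\bL$. We also denote by $\bL$ the local system on $X^{(k)}$ with fibers $\bL_{x_1+\dots+x_k}=\bL_{x_1}\otimes\dots\otimes\bL_{x_k}$. It is pulled back from a local system $\bL$ on $\Pic^kX$, which we pull back to $G^1_k$ as well. These constructions work in families. Since $H^\bullet(X,\bL)=H^1(X,\bL)\cong H^1(A)$, the K\"unneth formula gives
\begin{equation}\label{eqsym}
H^\bullet(X^{(k)},\bL)=H^k(X^{(k)},\bL)\cong\textstyle\bigwedge^kH^1(A).
\end{equation}

\item A pencil $\langle u,v\rangle\subset H^0(L)$ is written $f+B$, where $B$ is its base divisor and $f=v/u$ is its moving part, a rational function defined up to M\"obius transformations. The ramification divisor of $f$ is $R_f$, and $\Wr(u,v):=u\,dv-v\,du\in H^0(K+2L)$. We put $\rho=2d-h-2$. Standard results of Brill--Noether theory are taken from \cite{ACGH} and \cite[Ch.~XXI]{ACG}.

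\item \label{notcon} Let $Y$ be smooth and projective, with a local system $\bL$ of rank one and order at most two. Denote by $N^c\subset H^m(Y,\bL)$ the space of classes vanishing outside a closed subset of codimension at least $c$, and by $\Hg^c$ the largest Hodge substructure of level at most $m-2c$. We say that $(Y,\bL)$ {\em satisfies GHC} if $\Hg^c\subset N^c$ for all $m$ and $c$. Correspondences with coefficients in $\bL$ are defined on the associated double covers. An algebraic correspondence which raises degrees by $2i$ maps $N^c$ into $N^{c+i}$ \cite{AK}.
\end{enumerate}

\section{The cohomology of $S$}\label{secS}

In this section the cover $\pi$ is general. In particular, $X$ satisfies the Gieseker--Petri theorem.

\subsection{The covers of the canonical system}
The inverse image of $|K|\cong\bP^g$ in $\tX^{(2g)}$ is a disjoint union $S\sqcup S^-$, according to the parity of $h^0$. The parity changes when one point of a divisor is replaced by its conjugate \cite{Mu71,Mu74}. For $0\le k\le2g$ put
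\[
Z_k:=\{(D_1,D_2)\in X^{(k)}\times X^{(2g-k)}\ :\ D_1+D_2\in|K|\},
\]
and pull $\bL$ back to $Z_k$ from the first factor. All these varieties are finite and flat over $|K|$.

\begin{lemma}\label{lemsmooth}
The varieties $S$ and $Z_k$ are smooth.
\end{lemma}

\begin{proof}
At $(D_1,D_2)\in Z_k$, the cokernel of the differential of the addition map is $H^0(K|_{D_0})$, where $D_0=\gcd(D_1,D_2)$. So this map is transverse to $|K|$ if $H^0(K)\ra H^0(K|_{D_0})$ is onto, that is, if $h^0(D_0)=1$. This holds by the Gieseker--Petri theorem and the base point free pencil trick, because $K-2D_0$ is effective. The same argument applies to $S$, since $\tX^{(2g)}\ra X^{(2g)}$ is locally isomorphic to an addition map.
\end{proof}

For a reduced divisor $D$, the space of functions on the set of its liftings to $\tX$ is
\begin{equation}\label{eqfourier}
\bigotimes_{x\in D}(\bQ\oplus\bL_x)=\bigoplus_{D_1\le D}\bL_{D_1}.
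\end{equation}
For $D\in|K|$ the function $\varepsilon=(-1)^{h^0}$ belongs to $\bL_D$, and it trivializes $\bL$ on $|K|$. Multiplication by $\varepsilon$ exchanges $\bL_{D_1}$ and $\bL_{D-D_1}$. In particular, it lifts the involution $\iota(D_1,D_2)=(D_2,D_1)$ of $Z_g$ to $\bL$.

\begin{proposition}\label{propS}
There is an isomorphism of Hodge structures, compatible with the filtrations $N^\bullet$,
\[
H^m(S)\cong\bigoplus_{k=0}^{g-1}H^m(Z_k,\bL)\ \oplus\ H^m(Z_g,\bL)^\iota .
\]
\end{proposition}

\begin{proof}
Let $a:S\ra|K|$ and $a_k:Z_k\ra|K|$ be the projections. The functions on $a^{-1}(D)$ are the elements of \eqref{eqfourier} fixed by $\varepsilon$. Hence
\[
a_*\bQ\cong\bigoplus_{k<g}a_{k*}\bL\ \oplus\ (a_{g*}\bL)^\iota
\]
over the open set of reduced divisors. The maps are finite with smooth sources. So, up to shift, both sides are the intermediate extensions of these local systems, regarded as variations of type $(0,0)$. The isomorphism therefore extends to $|K|$ and induces an isomorphism of Hodge structures. By finiteness, a class on either side lies in $N^c$ exactly when it vanishes over the complement of a closed subset of $|K|$ of codimension at least $c$.
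\end{proof}

\subsection{The varieties of pencils}

\begin{proposition}\label{propZ}
Let $k\le g$ and $c=h-k$. Algebraic correspondences induce an isomorphism onto $H^m(Z_k,\bL)$ from
\[
\bigoplus_{i=0}^{c-1}H^{m-2i}(X^{(k)},\bL)(-i)\ \oplus\bigoplus_{i=c}^{c+1}H^{m-2i}(G^1_k,\bL)(-i).
\]
\end{proposition}

\begin{proof}
We use \cite[Theorem 4.1]{Ji} and its corollary for motives. Let $\cF$ be a coherent sheaf of rank $c$ and homological dimension at most $1$ on a smooth projective variety $Y$. Assume that the locus where $\cF$ has rank at least $c+i$ is empty or of codimension $i(c+i)$, and that $P=\bP(\cF)$ and $P'=\bP({\mathcal E}xt^1(\cF,\cO))$ are smooth. Then
\[
\bigoplus_{i=0}^{c-1}H^{m-2i}(Y)(-i)\oplus H^{m-2c}(P')(-c)\cong H^m(P).
\]
The maps are given by the powers of $c_1(\cO_P(1))$ and by the correspondence $P'\times_YP$.

Let $\cF$ be the cokernel of the differential $T_{X^{(k)}}\ra H^1(\cO_X)\otimes\cO$ of the Abel map. Its fiber at $D$ is $H^0(K-D)^*$, so $P=Z_k$. The kernel of the differential at $D$ is $H^0(D)/\bC$, so $P'$ is the universal $\bP^1$-bundle over the smooth variety $G^1_k$. The codimension hypothesis is the Brill--Noether theorem. Apply the formula on the double cover of $X^{(k)}$ defined by $\bL$, take anti-invariant parts, and use the projective bundle formula for $P'$.
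\end{proof}

\begin{lemma}\label{lemsym}
For a very general cover and $k\le g$, the pair $(X^{(k)},\bL)$ satisfies GHC.
\end{lemma}

\begin{proof}
The closure of the Prym locus contains the Jacobians \cite{Be77}, so the Mumford--Tate group of $H=H^1(A)$ is $GSp_{2g}$. Let $\theta\in\bigwedge^2H$ be the polarization. The summands of the Lefschetz decomposition of $\bigwedge^kH$ are then simple, of levels $k,k-2,\dots$. Hence $\Hg^c=\theta^c\wedge\bigwedge^{k-2c}H$. Now $\theta$ is a multiple of the class of the diagonal in $H^2(X\times X,\bL\boxtimes\bL)=H\otimes H$. So $\Hg^c$ is supported on the set of divisors $2D'+D''$ with $\deg D'=c$, which has codimension $c$.
\end{proof}

\subsection{The Abel map}
We normalize the intersection complex $IC_\T$ so that it is $\bQ$ on the smooth locus.

\begin{lemma}\label{lemabel}
We have $R\phi_*\bQ\cong IC_\T\oplus IC_\T(-1)[-2]$. The resulting surjection $H^{m+2}(S)\ra IH^m(\T)(-1)$ maps $N^{c+1}$ to classes vanishing outside a closed subset of codimension at least $c$.
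\end{lemma}

\begin{proof}
By the decomposition theorem \cite{Sa}, $R\phi_*\bQ$ is the sum of the two stated terms and of terms with smaller supports. Suppose $Y\subsetneq\T$ is maximal among these smaller supports. The fiber over a general $y\in Y$ is $\bP^r$ with $r$ odd. Welters' theorem \cite{We85} gives $g-\dim Y\geq r(r+1)/2$. As also $g-\dim Y\geq2$, we obtain $g-\dim Y\geq2r$.

By Verdier duality, the contribution of the terms supported on $Y$ to $H^\bullet(\bP^r)$ is symmetric about the degree $g-\dim Y$. It therefore consists of $H^{2r}(\bP^r)$ alone. This is impossible, because both $H^\bullet(\bP^r)$ and the contribution of the two copies of $IC_\T$ have even dimension.

Finally, if a class vanishes outside $Y'\subset S$ with $\dim Y'\le g-c-1$, its image vanishes outside $\phi(Y')$.
\end{proof}

\section{The family of varieties of pencils}\label{secfamily}

Let $T$ be a connected component of the moduli space of covers $\tX\ra X$ with a level $3$ structure on $\tX$. It is a smooth quasi-projective variety of dimension $n:=3h-3$ carrying a universal cover. It is finite and \'etale over the stack $\cM_h$, and it maps onto $\cR_h$. Let $\cQ$ be the complement of the zero section in the cotangent bundle of $T$. Its points are the nonzero quadratic differentials $\xi$ on the curves $X_t$.

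For $2\le d\le g$, let $p_d:\cG_d\ra T$ be the projective morphism with fibers $G^1_d(X_t)$. By \cite{AC} (see also \cite[Ch.~XXI]{ACG}), $\cG_d$ is smooth of pure dimension $2h+2d-5=n+\rho$, and the corresponding space over $\cM_h$ is irreducible.

\subsection{The critical locus}
Let $\Lambda_d\subset\cG_d\times_T\cQ$ be the zero scheme of the section $(x,\xi)\mapsto p_d^*\xi$ of the pull-back of $\Omega^1_{\cG_d}$. Let $q_d:\Lambda_d\ra\cQ$ be the projection.

\begin{lemma}\label{lempetri}
A point $(X,L,\langle u,v\rangle,\xi)$ of $\cG_d\times_T\cQ$ with values in a local scheme lies in $\Lambda_d$ if and only if there are $\alpha,\beta\in H^0(K-L)$ with
\begin{equation}\label{eqpetri}
\alpha u+\beta v=0,\qquad \alpha\,du+\beta\,dv=\xi .
\end{equation}
A closed point $(f+B,\xi)$ lies in $\Lambda_d$ if and only if $R_f+B\le\dv\xi$.
\end{lemma}

\begin{proof}
This is the usual computation of the Petri maps. We recall it in a form valid over any base. The quadruples $(X,L,u,v)$ form a $PGL_2$-bundle over $\cG_d$, on which we may test the vanishing of $p_d^*\xi$. Let $\cD$ be the sheaf of relative differential operators of order at most $1$ on $L$. The map $\cD\ra L^{\oplus2}$, $P\mapsto(Pu,Pv)$, has determinant $\Wr(u,v)$, so it is injective on each fiber. First order deformations of the quadruple are the sections of its cokernel.

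Dually, covectors are the sections of the cokernel of the injection $(K-L)^{\oplus2}\ra K\otimes\cD^*$. The covector $p_d^*\xi$ is the image of $\xi\in H^0(2K)\subset H^0(K\otimes\cD^*)$. Its vanishing is \eqref{eqpetri}.

Suppose $(u,v)=b(u_0,v_0)$, where $u_0$ and $v_0$ have no common zero. Then \eqref{eqpetri} says that, for some section $e'$,
\begin{equation}\label{eqbase}
(\alpha,\beta)=e'(-v_0,u_0),\qquad \xi=b\,e'\Wr(u_0,v_0).
\end{equation}
This gives the last assertion.
\end{proof}

\begin{notation}
For $\xi\in\cQ$, let $\Pen(\xi)$ be the set of base point free pencils $f$ with $R_f\le\dv\xi$. They have degree at most $g$. For $f\in\Pen(\xi)$ put $E_f:=\dv\xi-R_f\in|K-2L|$, where $L=f^*\cO(1)$. Let $\Lambda_d^0\subset\Lambda_d$ be the open set where the pencil has no base point.
\end{notation}

\begin{lemma}\label{lemLambda}
The map $q_d$ is finite. The scheme $\Lambda_d$ is a local complete intersection of pure dimension $n$, and it is smooth wherever $q_d$ is unramified.
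\end{lemma}

\begin{proof}
Given $\xi$, there are finitely many choices for $B$ and $R_f$, hence for $L=f^*\cO(1)$, since $R_f\in|K+2L|$. The Wronski map $G(2,H^0(L))\ra|K+2L|$ is finite, because it pulls $\cO(1)$ back to the Pl\"ucker bundle. So the proper map $q_d$ is finite.

By generic smoothness, $q_d$ maps each component of $\Lambda_d$ into the conormal variety of its image in $T$. So $\dim\Lambda_d\le n$. On the other hand, $\Lambda_d$ is defined by $\dim\cG_d$ equations in a smooth variety of dimension $\dim\cG_d+n$.

In local coordinates, let $J$ be the Jacobian matrix of $p_d$ and $H$ the Hessian matrix of $\xi\cdot p_d$. The linearization of the equations is $(\dot x,\dot\xi)\mapsto H\dot x+{}^tJ\dot\xi$. As $H$ is symmetric, this map is onto if and only if $\ker H\cap\ker J=0$. This intersection is the kernel of $dq_d$.
\end{proof}

\subsection{The hyperelliptic fibers}

\begin{lemma}\label{lemhyp}
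If $X$ is hyperelliptic and $d\le g$, then $H^i(G^1_d,\bL)=0$ for $i\le\rho$.
\end{lemma}

\begin{proof}
Every base point free pencil of degree at most $g$ is composed with the $g^1_2$. So $G^1_d$ has a stratification with strata homeomorphic to $U_r\times X^{(d-2r)}$, $r\geq1$, where $U_r$ is the space of base point free pencils of degree $r$ on $\bP^1$. The local system is constant along $U_r$.

The variety $U_r$ is the complement of the resultant divisor in $G(2,r+1)$, so it is smooth and affine of dimension $2r-2$. By \eqref{eqsym}, the compactly supported cohomology of $\bL$ on each stratum vanishes in degrees less than $(2r-2)+(d-2r)=d-2$. Since $d\le g$, we have $\rho\le d-3$.
\end{proof}

\subsection{The direct image}\label{subsecimage}
Fix $d\le g$ with $\rho\geq0$. Let $M^i$ be the $i$-th perverse cohomology of $Rp_{d*}\bL[n+\rho]$. By \cite{Sa} it is a pure Hodge module, and
\begin{equation}\label{eqdec}
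Rp_{d*}\bL[n+\rho]\cong\bigoplus_iM^i[-i].
\end{equation}
We view the graded module $\gr^FM^i$ as a coherent sheaf on the cotangent bundle of $T$. Its support is the characteristic variety of $M^i$.

\begin{proposition}\label{propimage}
\begin{enumerate}
\item The sheaf $\cN:=(\gr^FM^0)|_\cQ$ is the direct image under $q_d$ of a line bundle on $\Lambda_d$.
\item For a general cover, $H^i(G^1_d,\bL)=0$ when $i\neq\rho$.
\end{enumerate}
\end{proposition}

\begin{proof}
Consider the Koszul complex of the section $p_d^*\xi$ on $\cG_d\times_T\cQ$, placed in degrees $\le0$. Laumon's formula, together with Saito's strictness theorem, says that $(\gr^FM^i)|_\cQ$ is the $i$-th higher direct image on $\cQ$ of this complex twisted by $\omega_{\cG_d/T}\otimes\bL$ (see \cite{La} and \cite[\S2]{PS}). By Lemma \ref{lemLambda}, the complex resolves $\cO_{\Lambda_d}$ and $q_d$ is finite. This proves (1).

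It also shows that, for $i\neq0$, the characteristic variety of $M^i$ lies in the zero section. So $M^i$ is a shifted local system on $T$. By \eqref{eqdec}, for $i<0$ its fiber at a hyperelliptic point is a summand of $H^{\rho+i}(G^1_d,\bL)$, which vanishes by Lemma \ref{lemhyp}. Hence $M^i=0$ for $i<0$, and (2) follows by Poincar\'e duality.
\end{proof}

We denote by $\bV_d$ the variation of Hodge structure $R^\rho p_{d*}\bL$ on the open set of $T$ over which $p_d$ is smooth. For each subvariation $\bW\subset\bV_d$, the intermediate extension $IC(\bW)$ is a direct summand of the Hodge module $M^0$.

\subsection{The trigonal locus}\label{subsectrig}
Assume $g\geq5$. Fix a point $t_0\in T$ such that $X_{t_0}$ is hyperelliptic with simple Jacobian. Consider the set of curves in $T$ which admit a map of degree between $2$ and $g$ onto a curve of positive genus. Its closure does not contain $t_0$, since abelian subvarieties specialize. Let $T^0\subset T$ be the complement of this closure and of the hyperelliptic locus.

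Choose a component of $\cG_3$ with a point over $t_0$. Let $\overline T_3$ be its image in $T$, and put $T_3=\overline T_3\cap T^0$. A non-hyperelliptic trigonal curve of genus $h\geq6$ has a unique $g^1_3=|L|$, and $h^0(K-2L)=h-4$ by Clifford's theorem. So, by Lemma \ref{lempetri}, $p_3$ is an embedding over $T^0$. The variety $T_3$ is smooth of dimension $2h+1$, and over $T_3$ the map $q_3$ identifies $\Lambda_3$ with the conormal bundle of $T_3$ minus its zero section.

\begin{lemma}\label{lemtrig}
On a trigonal curve, every $f\in\Pen(\xi)$ is composed with the $g^1_3$. In particular $g^1_3\in\Pen(\xi)$ whenever $\Pen(\xi)$ is not empty.
\end{lemma}

\begin{proof}
Put $\omega=\xi/df$. The forms $\omega$, $f\omega$ and $f^2\omega$ are holomorphic, so their traces under the triple cover $X\ra\bP^1$ vanish. If $f$ were not a function on $\bP^1$, then $1,f,f^2$ would be a basis of $\bC(X)$ over $\bC(\bP^1)$. The trace form being nondegenerate, $\omega$ would be zero.
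\end{proof}

\section{Monodromy and Hodge substructures: outline of the proof of Theorem \ref{mainthm}}\label{secoutline}

\subsection{Three propositions}
By \eqref{eqsym} and Propositions \ref{propZ} and \ref{propimage}, for a general cover
\begin{equation}\label{eqiota}
H^{g-3}(G^1_g,\bL)(-1)\cong H^{g-1}(Z_g,\bL).
\end{equation}
The involution $\iota$ therefore splits $\bV_g$ into eigenspaces $\bV_g^+\oplus\bV_g^-$. This is the involution used to define $\bK_1$.

In the next three statements $g\geq5$, $d\le g$ and $\rho\geq0$.

\begin{proposition}\label{propA}
If $\bW\subset\bV_d$ is a nonzero subvariation, the characteristic variety of $IC(\bW)$ contains the conormal bundle of $T_3$.
\end{proposition}

\begin{proposition}\label{propB}
In a direct sum decomposition of $M^0$, the number of summands whose characteristic variety contains the conormal bundle of $T_3$ is at most one if $d<g$, and at most two if $d=g$.
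\end{proposition}

\begin{proposition}\label{propC}
The variations $\bV_d$, $\bV_g^+$ and $\bV_g^-$ have nonzero components of type $(\rho,0)$, where $\rho$ is their weight.
\end{proposition}

\subsection{Proofs of the theorems}

\begin{proof}[Proof of Theorem \ref{thmmon}]
By Propositions \ref{propA} and \ref{propB}, $\bV_d$ has at most one irreducible summand if $d<g$, and at most two if $d=g$. By Proposition \ref{propC}, the summands are $\bV_d$ in the first case and $\bV_g^\pm$ in the second, and each has a component of type $(\rho,0)$.
\end{proof}

\begin{corollary}\label{corlevel}
Let $g\geq3$ and $d\le g$. For a very general cover, every nonzero Hodge substructure of $H^\rho(G^1_d,\bL)$ has level $\rho$. In particular $(G^1_d,\bL)$ satisfies GHC.
\end{corollary}

\begin{proof}
The first assertion is trivial for $\rho\le1$, so we may assume $g\geq5$. Let $t$ be Hodge generic for $\bV_d$. This excludes a countable union of proper closed subvarieties \cite{CDK}. Every Hodge substructure of the fiber at $t$ remains a Hodge substructure, with the same Hodge numbers, under parallel transport. Hence $\Hg^1$ is monodromy invariant, and it is the fiber of a subvariation with no component of type $(\rho,0)$. By Theorem \ref{thmmon} it is zero. The second assertion follows from Proposition \ref{propimage}(2).
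\end{proof}

\begin{proof}[Proof of Theorem \ref{mainthm} and Corollary \ref{maincor}]
By Proposition \ref{propZ}, Lemma \ref{lemsym}, Corollary \ref{corlevel} and Convention (\ref{notcon}), the pair $(Z_k,\bL)$ satisfies GHC for $k\le g$. By Proposition \ref{propS}, so does $S$. The surjection of Lemma \ref{lemabel} maps $\Hg^{c+1}H^{m+2}(S)$ onto $\Hg^cIH^m(\T)$, by semisimplicity. This proves the theorem. The corollary follows in the same way from the surjection $\phi_*:H_m(S)\ra W_{-m}H_m(\T)$ and Poincar\'e duality on $S$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmdec}]
For $c=h-k$ we have $\dim G^1_k=g-1-2c$. By Proposition \ref{propimage}(2), the terms involving $G^1_k$ in Proposition \ref{propZ} occur only for $m=g\pm1$. Thus \eqref{eqsym} and Proposition \ref{propS} give
\[
H^m(S)\cong\bigoplus_{i\geq0}H^{m-2i}(A)(-i)
\]
for $m<g-1$, and the same formula with the additional term $\bigoplus_c\bK_c$ for $m=g-1$. By Lemma \ref{lemabel}, $H^m(S)\cong IH^m(\T)\oplus IH^{m-2}(\T)(-1)$. The formulas follow by induction on $m$ and cancellation. The last assertion is Corollary \ref{corlevel}.
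\end{proof}

\section{The local structure of the critical locus}\label{seclocal}

From now on $g\geq5$.

\subsection{Rigid pencils}
A nonconstant function $F$ defines an element of $\Pen(\xi)$ exactly when
\begin{equation}\label{eqthree}
\frac{\xi}{dF},\quad \frac{F\xi}{dF},\quad \frac{F^2\xi}{dF}\qquad\text{are holomorphic.}
\end{equation}
This condition is invariant under M\"obius transformations of $F$. It also makes sense for functions with coefficients in an Artin ring.

Given $f\in\Pen(\xi)$, call $y\in\bC(X)$ {\em admissible} if $F=f+\epsilon y$ satisfies \eqref{eqthree}, where $\epsilon^2=0$. With $\omega=\xi/df$ and $y'=dy/df$, the first two conditions imply that
\begin{equation}\label{eqadm}
y'\omega\ \text{ and }\ y\omega\ \text{ are holomorphic away from the poles of }f.
\end{equation}
At the poles of $f$ the same holds with $(f,y)$ replaced by $(1/f,-y/f^2)$. We say that $f$ is {\em rigid} for $\xi$ if every admissible $y$ lies in $\langle1,f,f^2\rangle$.

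The following estimates are proved in Section \ref{appdim}.

\begin{proposition}\label{propdim}
Over $T^0$:
\begin{enumerate}
\item the set of $\xi$ for which $\Pen(\xi)$ has more than one element has dimension at most $n-1$;
\item the set of $\xi$ for which some element of $\Pen(\xi)$ is not rigid has dimension at most $n-2$.
\end{enumerate}
\end{proposition}

\subsection{Adding base points}
Let $f\in\Pen(\xi)$ have degree $j\le d$. Put $k=d-j$ and $\ell=\deg E_f=2g-2j\geq2k$.

\begin{lemma}\label{lemfiber}
Suppose $f$ is rigid. Then the part of the scheme $q_d^{-1}(\xi)$ supported at pencils with moving part $f$ is the scheme of subdivisors of degree $k$ of $E_f$. In particular, at $(f,\xi)$ the scheme $\Lambda_j$ is smooth and $q_j$ is an immersion.
\end{lemma}

The scheme of subdivisors is the fiber over $E_f$ of the finite flat map $X^{(k)}\times X^{(\ell-k)}\ra X^{(\ell)}$.

\begin{proof}
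Consider a point $\langle u,v\rangle$ of this part of the fiber with values in an Artin local ring, and put $F=v/u$. By \eqref{eqpetri}, the three forms in \eqref{eqthree} are $\beta u$, $\beta v$ and $-\alpha v$. So they are holomorphic.

By induction on the length of the ring, we can change the basis $u,v$ so that $F=f$. Indeed, at each step $F=f+\epsilon y$, with $\epsilon$ killed by the maximal ideal. Then $y$ is admissible, so it lies in $\langle1,f,f^2\rangle$, and a M\"obius transformation removes it.

Write $f=v_0/u_0$, where $u_0,v_0$ have no common zero. Then $(u,v)=b(u_0,v_0)$, and by \eqref{eqbase} the relative divisor of $b$ is a subdivisor of $E_f$. Conversely, each subdivisor gives a point of the fiber, from which it is recovered as the base scheme. For the last assertion take $d=j$ and use Lemma \ref{lemLambda}.
\end{proof}

\begin{corollary}\label{cornormal}
Over $T^0$, the scheme $\Lambda_j^0$ is normal for every $j\le g$.
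\end{corollary}

\begin{proof}
It is a local complete intersection. It is smooth in codimension one by Proposition \ref{propdim}(2) and Lemma \ref{lemfiber}.
\end{proof}

Let $\cO$ be the analytic local ring of $\cQ$ at $\xi$. By Proposition \ref{propimage}(1), the analytic stalk of $\cN$ decomposes as an $\cO$-module:
\begin{equation}\label{eqNf}
\cN_\xi\cong\bigoplus_{f\in\Pen(\xi),\ \deg f\le d}\cN_f .
\end{equation}
Here $\cN_f$ is the product of the analytic local rings of $\Lambda_d$ at the points $(f+B,\xi)$.

\begin{lemma}\label{lemsummand}
If $f$ is rigid, the support of every nonzero direct summand of the $\cO$-module $\cN_f$ contains the image of the germ of $\Lambda_j$ at $(f,\xi)$.
\end{lemma}

\begin{proof}
By Lemma \ref{lemfiber}, the local ring of this germ is a quotient $\cO/I$. Over the germ, the divisors $E_f$ form a relative effective divisor. Let $Y$ be the space of its subdivisors of degree $k$. The ring of functions $\cO_Y$ is free over $\cO/I$.

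By \eqref{eqbase}, adding base points defines a morphism $Y\ra\Lambda_d$ over $\cQ$, and hence a map $\cN_f/I\cN_f\ra\cO_Y$. By Lemma \ref{lemfiber} this map is an isomorphism modulo the maximal ideal of $\cO$. Since its target is free, it is an isomorphism.

Let $\cP\neq0$ be a direct summand of $\cN_f$. Then $\cP/I\cP$ is projective over $\cO/I$, and it is nonzero by Nakayama's lemma. So its support is the whole germ.
\end{proof}

\section{The characteristic variety along the trigonal locus}\label{sectrig}

\subsection{Proof of Proposition \ref{propA}}
Let $\cN_\bW$ be the restriction of $\gr^FIC(\bW)$ to $\cQ$, and let $\Sigma$ be its support. The sheaf $\cN_\bW$ is a direct summand of $\cN$. Characteristic varieties of holonomic modules have pure dimension $n$, so $\Sigma$ is a union of components of $q_d(\Lambda_d)$.

\smallskip
{\em Step 1: $\Sigma$ has a point over some $t_1\in T_3$.}
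The image of $\Sigma$ in $T$ is closed. Suppose it contains no divisor through $t_0$. Then $\bW$ extends to a local system near $t_0$, and $IC(\bW)$ is the shift of this extension. By \eqref{eqdec}, its fiber at $t_0$ is a summand of $H^\rho(G^1_d(X_{t_0}),\bL)$. This contradicts Lemma \ref{lemhyp}.

So the image of $\Sigma$ contains a divisor through $t_0$. At $t_0$ this divisor meets $\overline T_3$ in dimension at least $2h$, while the hyperelliptic locus has dimension $2h-1$. Hence it contains a point $t_1\in T_3$.

\smallskip
The components of the $\Lambda_j$ are conical, so they have closed images in $T$. We now work over a Zariski neighborhood of $t_1$ in $T^0$, so small that every component of every $\Lambda_j$ has a point over $t_1$.

Let $j$ be the least integer such that $\Lambda_j$ has a component $\Gamma$ with $q_j(\Gamma)\subset\Sigma$. Then $3\le j\le d$, and we must show that $j=3$. A general point of $\Gamma$ lies in $\Lambda_j^0$. Otherwise $q_j(\Gamma)$ would be contained in $q_{j-1}(\Lambda_{j-1})$, and would be one of its components.

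\smallskip
{\em Step 2: $\Gamma\subset\Lambda_j^0$.}
The pencils with a base point are the image, under a finite map, of the universal curve over $\cG_{j-1}$. So they form a divisor in the smooth variety $\cG_j$. Suppose $\Gamma$ meets the inverse image of this divisor. The intersection then has dimension $n-1$. By Proposition \ref{propdim}(2), it contains a point $w=(f_1+B_1,\xi)$, with $B_1\neq0$, such that all elements of $\Pen(\xi)$ are rigid.

Let $\Gamma'$ be an analytic branch of $\Gamma$ at $w$. We claim that, in \eqref{eqNf}, the germ $q_j(\Gamma')$ is not contained in the support of $\cN_f$ for any $f\neq f_1$. By Proposition \ref{propdim}(1), $w$ is a limit of points $(f',\xi')\in\Gamma'\cap\Lambda^0_j$ with $\Pen(\xi')=\{f'\}$. The points of $\Lambda_d$ over $\xi'$ have the form $f'+B'$. Their limits have the form $f_1+B_1+B$, with moving part $f_1$. This proves the claim.

The Krull--Schmidt theorem holds for finite modules over the henselian ring $\cO$. So the stalk of $\cN_\bW$ at $\xi$ is isomorphic to a sum $\bigoplus_f\cP_f$, where $\cP_f$ is a direct summand of $\cN_f$. Its support contains $q_j(\Gamma')$, so $\cP_{f_1}\neq0$ by the claim. By Lemma \ref{lemsummand}, $\Sigma$ contains the image of a component of $\Lambda_{\deg f_1}$. This contradicts the choice of $j$.

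\smallskip
{\em Step 3: $j=3$.}
By Step 2 and Corollary \ref{cornormal}, $\Gamma$ is a connected component of $\Lambda_j$. Take a point of $\Gamma$ over $t_1$, and let $|L|$ be the $g^1_3$ of $X_{t_1}$. By Lemma \ref{lemtrig}, $j=3r$ and the point is
\[
(\langle u,v\rangle,\ e\Wr(u,v)),\qquad u,v\in\operatorname{Sym}^rH^0(L),\quad e\in H^0(K-2rL).
\]
Keep $e$ fixed and let $(u,v)$ run over all linearly independent pairs in $\operatorname{Sym}^rH^0(L)$. We obtain a connected subset of $\Lambda_j$, as one sees by taking $(\alpha,\beta)=e(-v,u)$ in \eqref{eqpetri}. So this subset lies in $\Gamma$. If $r\geq2$ it contains pencils with base points, contrary to Step 2.

Hence $j=3$. Since $\Gamma$ has a point over $t_1$, its image is dense in the conormal bundle of $T_3$. \hfill\qed

\subsection{Proof of Proposition \ref{propB}}
Let $t\in T_3$ be general, and let $|L|$ be the $g^1_3$ of $X=X_t$. Choose local coordinates $(a,b)$ on $T$ at $t$ such that $T_3=\{a=0\}$, and put $\Delta=\{b=0\}$. An element $\xi$ of the conormal space $H^0(K-2L)$ is a linear function on $\Delta$.

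For a perverse sheaf $M$ on $T$, consider the stalk at $t$ of the vanishing cycles of $M|_\Delta$ with respect to $\xi$. As $\xi$ varies in a dense Zariski open set, these stalks form a local system $\mu(M)$. It is additive in $M$, and it is nonzero exactly when the characteristic variety of $M$ contains the conormal bundle of $T_3$ \cite[Ch.~VIII--X]{KS}. It is enough to show that $\mu(M^0)$ has length at most one if $d<g$, and at most two if $d=g$.

\smallskip
{\em The vanishing cycles.}
Put $k=d-3$ and $\ell=2h-8$. By Lemma \ref{lemtrig}, every point of $q_d(\Lambda_d)$ over $t$ is conormal to $T_3$. So $p_d$ is transverse to $\Delta$ near $t$, and $\cG_\Delta=p_d^{-1}(\Delta)$ is smooth of dimension $\rho+h-4=2k$. By \eqref{eqdec} and proper base change, $\mu(M^0)$ is a direct summand of the vanishing cohomology of $\xi\circ p_d$ on $\cG_\Delta$, with coefficients in $\bL$.

Let $\xi$ be general, with divisor $E\in|K-2L|$. We will see below that $E$ is reduced. By Proposition \ref{propdim} and Lemma \ref{lemfiber}, $q_d^{-1}(\xi)$ consists of the reduced points $g^1_3+B$, where $B\le E$ has degree $k$. By Lemma \ref{lemLambda}, near each of them $\Lambda_d$ is smooth, and it maps isomorphically onto the conormal bundle $\{a=0,\ \xi_b=0\}$. The critical scheme of $\xi\circ p_d$ on $\cG_\Delta$ is the inverse image of $\{b=0,\ \xi_a=\xi\}$, which is transverse to this bundle. So the critical points over $t$ are the points $g^1_3+B$, and they are nondegenerate.

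The vanishing cohomology of a nondegenerate critical point is a line, on which the orthogonal group of the Hessian acts by the determinant. Here $\xi\circ p_d$ vanishes on $g^1_3+X^{(k)}$, whose tangent space is therefore a maximal isotropic subspace. The stabilizer of such a subspace lies in the special orthogonal group, so the line is trivialized. Thus the vanishing cohomology is the local system
\begin{equation}\label{eqmu}
\xi\longmapsto\bigoplus_{B\le E,\ \deg B=k}\bL_B .
\end{equation}

\smallskip
{\em The monodromy.}
A general trigonal curve is a general member of its class on a balanced scroll. For $h=6$, the system $|K-2L|$ gives the projection of degree $4$ of a general curve of type $(3,4)$ in $\bP^1\times\bP^1$. For $h=7$ it maps $X$ onto a plane sextic with an ordinary triple point. For $h\geq8$ it is very ample. In each case a general pencil in $|K-2L|$ defines a simply branched cover $X\ra\bP^1$ of degree $\ell$.

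Write the fiber of $\tX\ra\bP^1$ as $\{\pm e_1,\dots,\pm e_\ell\}$. The monodromy group is generated by reflections $e_i\leftrightarrow\pm e_{i'}$, and it is transitive because $\tX$ is connected. After adjusting the signs along a spanning tree of these reflections, the group contains the symmetric group. By transitivity it also contains a reflection $e_i\leftrightarrow-e_{i'}$. So it is the Weyl group $W(D_\ell)$.

The representation \eqref{eqmu} has as a basis the monomials $\prod_{i\in I}e_i$ with $|I|=k$. The even sign changes act on such a monomial by a character which determines $I$ up to complement, and the symmetric group permutes these characters transitively. So \eqref{eqmu} is irreducible if $2k\neq\ell$, and has length at most two if $2k=\ell$. Finally, $2k=\ell$ means $d=g$. \hfill\qed

\section{Appendix}\label{secAppx}

\subsection{Differentials vanishing on two fibers}
We work over $T^0$. For $j\geq3$ and $m\geq2$, let $Y_{j,m}$ be the variety of triples $(f,\xi,\Phi)$, where $(f,\xi)\in\Lambda_j^0$ and $\Phi$ is an effective divisor of degree $m$ on the target of $f$ with $f^*\Phi\le E_f$.

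\begin{lemma}\label{lemtwo}
We have $\dim Y_{j,m}\le n-1$. If $\Phi$ is required to lie in a proper closed $PGL_2$-invariant subset of $|\cO_{\bP^1}(m)|$, the dimension is at most $n-2$.
\end{lemma}

\begin{proof}
Once $f$ and $E_f-f^*\Phi$ are given, $\Phi$ is arbitrary. So the second assertion follows from the first. Since $Y_{j,m}\ra\Lambda_j^0$ has finite fibers, we must show that it dominates no component.

Suppose it dominates a component $\Gamma$. Let $(f,\xi)\in\Gamma$ be general, and put $L=f^*\cO(1)$. All nonzero elements of $H^0(K-2L)$ give points of $\Gamma$, so a general member of $|K-2L|$ contains two fibers of $f$. Hence
\[
h^0(K-4L)>0,\qquad h^0(K-2L)\le h^0(K-4L)+2 .
\]
Write $f_*\cO_X=\cO\oplus\bigoplus_{i=1}^{j-1}\cO(-a_i)$ with $a_1\le\dots\le a_{j-1}$. Then $\sum a_i=h+j-1$ and $h^0(K-sL)=\sum\max(a_i-s-1,0)$ for $s\geq0$. So $a_{j-1}\geq6$, and the other $a_i$ are at most $3$.

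We now use an argument familiar from the inequalities between scrollar invariants (compare \cite{Oh}). The sum of all the summands but the last is not a subalgebra, since its rank $j-1$ does not divide $j$. So multiplication induces a nonzero map from a product of two of them to $\cO(-a_{j-1})$. This forces $a_{j-1}=6$, hence $h+j-1\le3j$. As $K-4L$ is effective, we get
\[
K=4L,\qquad h=2j+1,\qquad h^0(K-2L)=3 .
\]
The image of $\Gamma$ in $\cG_j$ therefore has dimension $n-3=2h+2j-5=\dim\cG_j$. By irreducibility over $\cM_h$, the closed condition $K=4L$ holds for every pencil of degree $j$ on every curve of genus $h$. This fails for $g^1_2+B$ on a hyperelliptic curve, with $B$ general of degree $j-2$.
\end{proof}

\subsection{Proof of Proposition \ref{propdim}}\label{appdim}
We consider the data $(X,\xi,f,y)$, with $f\in\Pen(\xi)$, of the following two kinds:
\begin{enumerate}
\item $y$ defines an element of $\Pen(\xi)$ other than $f$;
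\item $y$ is admissible for $f$ and $y\notin\langle1,f,f^2\rangle$.
\end{enumerate}
The degrees of $f$ and $y$ are bounded, so these data form finitely many algebraic families.

\smallskip
{\em The case $\bC(f,y)=\bC(X)$.}
We show that such $\xi$ form a set of dimension at most $2h-2\le n-2$. By stratifying, we may consider a family over a smooth irreducible base such that $f$ and $y$ are morphisms on the total space. We may also assume that the reduced polar divisors of $y$ and $y/f^2$ are \'etale over the base.

Let $\delta$ be a tangent vector at a general point of the base, and lift it locally to the total space. The meromorphic form
\[
\nu_\delta:=\delta f\,dy-\delta y\,df
\]
on $X$ does not depend on the lifting. If $\nu_\delta=0$, the image of $X$ in $\bP^1\times\bP^1$ does not move to first order along $\delta$.

For data of the first kind,
\[
\nu_\delta\,\frac{\xi}{df\,dy}=\frac{\delta f}{df}\,\xi-\frac{\delta y}{dy}\,\xi .
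\]
This is a holomorphic $1$-form, because the local vector fields $\delta f/df$ and $\delta y/dy$ have poles bounded by $R_f$ and $R_y$.

For data of the second kind,
\[
\nu_\delta\,\frac{\xi}{df^2}=\delta f\cdot y'\omega-\delta y\cdot\omega .
\]
Choose the lifting tangent to the polar divisor of $y$. Then the poles of $\delta y$ are bounded by those of $y$, and by \eqref{eqadm} the form is holomorphic away from the poles of $f$. It is unchanged by the substitution $(f,y)\mapsto(1/f,-y/f^2)$, so it is holomorphic everywhere.

In both cases the forms $\nu_\delta$ lie in a space of dimension $h$. So the image curves depend on at most $h$ parameters. The image curve determines $(X,f)$, and then $\xi$ depends on $h^0(K-2f^*\cO(1))\le h-2$ parameters.

\smallskip
{\em The case $\bC(f,y)\neq\bC(X)$.}
By the definition of $T^0$, we have $\bC(f,y)=\bC(f_0)$ with $\deg f_0\geq3$. Write $f=\bar f\circ f_0$ and $y=\bar y\circ f_0$. Since $R_f=R_{f_0}+f_0^*R_{\bar f}$, we have $f_0\in\Pen(\xi)$. Let $\Phi$ be the largest divisor on $\bP^1$ with $f_0^*\Phi\le E_{f_0}$. Then $R_{\bar f}\le\Phi$.

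For data of the first kind, also $R_{\bar y}\le\Phi$, and one of $\bar f,\bar y$ has degree at least $2$. So $\deg\Phi\geq2$, and Lemma \ref{lemtwo} gives assertion (1).

For data of the second kind, Lemma \ref{lemtwo} gives the bound $n-2$ when $\Phi$ is not reduced. Suppose that $\Phi$ is reduced. By \eqref{eqadm}, away from the poles of $\bar f$, the poles of $d\bar y/d\bar f$ are bounded by $\Phi-R_{\bar f}$. So $d\bar y$ vanishes on $R_{\bar f}$ and has at most simple poles, hence no poles. The same holds at the poles of $\bar f$ after the substitution above.

Thus $\bar f+\epsilon\bar y$ is a first order deformation of the morphism $\bar f$ with constant ramification divisor. It is not induced by a M\"obius transformation. So $r=\deg\bar f\geq2$, and $R_{\bar f}$ is a critical value of the finite Wronski map $G(2,r+1)\ra\bP^{2r-2}$. The divisors $\Phi$ of a given degree which contain such a critical value form a proper closed $PGL_2$-invariant subset. Lemma \ref{lemtwo} now gives assertion (2). \hfill\qed

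\subsection{Proof of Proposition \ref{propC}}
Let the cover be general, and put $G=G^1_d$ and $\eta=\bL\otimes\cO$. The component of type $(\rho,0)$ is $H^0(G,\omega_G\otimes\eta)$.

Choose a Poincar\'e bundle $\cL$ on $X\times\Pic^dX$, trivial along one point of $X$. Let $E^0\ra E^1$ be a complex of vector bundles on $\Pic^dX$ computing its direct image. Then $\operatorname{rk}E^1-\operatorname{rk}E^0=g-d$, and $\det E^1\otimes(\det E^0)^{-1}$ is algebraically equivalent to the theta divisor $\T_X$ \cite[Ch.~VII]{ACGH}. Let $U$ be the tautological bundle on the Grassmann bundle $G(2,E^0)$. The variety $G$ is the zero scheme of a regular section of $U^*\otimes E^1$. By adjunction,
\[
\omega_G\cong(\det E^1)^2\otimes(\det E^0)^{-2}\otimes(\det U^*)^{g-d}.
\]
For $x,x'\in X$, the expression $u(x)v(x')-u(x')v(x)$ defines a section of $\det U^*\otimes\cL_x\otimes\cL_{x'}$. It is nonzero at a given point of $G$ when $x,x'$ are general. The bundle
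\[
\omega_G\otimes\eta\otimes(\det U^*\otimes\cL_x\otimes\cL_{x'})^{d-g}
\]
is the pull-back of a translate of $\cO(2\T_X)$, so it is globally generated. Hence $\omega_G\otimes\eta$ has nonzero sections.

Now let $d=g$. The isomorphism \eqref{eqiota} is induced by the variety of triples $(V,D_1,D_2)$ with $V\in G$, $D_1\in|V|$ and $D_2\in|K-D_1|$. Its part with $h^0(D_1)=r+1$ has dimension at most $g-1-r(r-1)$. So, as a cycle, it is the closure of the $\bP^1\times\bP^1$-bundle $\{(D_1,D_2)\in Z_g:h^0(D_1)=2\}$ over $W^1_g\setminus W^2_g$. On this bundle $\iota$ covers the involution $L\mapsto K-L$. Computing \eqref{eqiota} on an equivariant smooth projective model, we see that $\iota$ acts on $H^0(G,\omega_G\otimes\eta)$ through this birational involution of $G$.

Here $\omega_G\otimes\eta$ is the pull-back of $\cO(2\T_X)\otimes\eta$. The Jacobian is indecomposable and $\eta$ is nontrivial. So the sections of this bundle identify $L$ only with $K-L+\gamma$, for a fixed nonzero $\gamma\in JX$. They therefore separate a general $L\in W^1_g$ from $K-L$. Since $\iota$ exchanges the fibers of $\omega_G\otimes\eta$ at these two points, both of its eigenspaces are nonzero. \hfill\qed

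\end{document}
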